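\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cN}{{\cal N}}
\newcommand{\re}{\mathop{\rm Re}}
\newcommand{\im}{\mathop{\rm Im}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\prf}{\noindent\underline{Proof:}\ }
\newcommand{\finprf}{\null\hfill\rule{5pt}{5pt}\par\medskip}

\begin{document}

\begin{center}
{\LARGE\sffamily Nested Bethe ansatz and exact entropy\\[1.2ex]
for octagonal rectangle--triangle tilings}\\[3ex]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove the formula predicted in 1996 by de Gier and Nienhuis for the
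entropy of Cockayne's octagonal random tiling, in the whole fourfold
symmetric phase. At the eightfold symmetric point the entropy per vertex is
$\log4-\sqrt2\log(1+\sqrt2)$. The formula holds for tilings of a square
torus, and also for tilings of a planar square with straight boundary.
The main step is an exact expression for the largest eigenvalue of a
transfer matrix at finite size. One level of the nested Bethe equations is
solved by a Fej\'er--Riesz factorisation, and the remaining equations are
real and strongly monotone.
\end{abstract}

\begin{center}
MSC: 82B23, 52C23, 05A16
\end{center}

\section{Introduction}

Random tilings were proposed by Elser \cite{El} and Henley \cite{He} as models
of quasicrystals stabilised by entropy. The basic quantity is the
exponential growth rate of the number of tilings. When the symmetry is not
crystallographic, exact values have been proposed for very few models. Widom
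\cite{Wi} found a Bethe ansatz for the twelvefold square--triangle tiling,
and Kalugin \cite{Ka} solved its continuum equations. De Gier and Nienhuis
then treated the eightfold model of Cockayne \cite{Co} in \cite{GN1,GN2}, and a
tenfold model in \cite{GN3}. See \cite{Ni} for a review.

The tiles of Cockayne's model are the unit square, its half cut along a
diagonal, and the $1\times\sqrt2$ rectangle. A tiling of the square torus of
side $a+b\sqrt2$, with $a,b$ positive integers, has
$$D=a^2+2ab+2b^2$$
vertices. In these variables, the prediction of \cite{GN1,GN2} is that the
logarithm of the number of tilings is asymptotically
\begin{equation}\label{eq:S}
S(a,b)=D\Big[{\sf H}\Big(\frac{a^2}{2D}\Big)+{\sf H}\Big(\frac{b^2}{D}\Big)-\log2\Big],
\qquad {\sf H}(x)=-x\log x-(1-x)\log(1-x).
\end{equation}
Indeed $S/(a+b\sqrt2)^2$ is formula (42) of \cite{GN2}, whose parameter is
given by $\tan(\frac\pi8+\frac\gamma4)=\frac a{a+2b}$. Eightfold symmetry
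corresponds to $a/b\to\sqrt2$.

The derivation in \cite{GN2} uses a nested Bethe ansatz with three families
of complex roots, and it is not a proof. It takes for granted the sector
that contains the largest eigenvalue. It also assumes, on numerical
evidence, that the roots of this eigenvalue fill two curves without holes,
and it solves the equations when these curves have common endpoints. For the
six-vertex model, which has a single family of roots, statements of this
kind have been proved in \cite{YY1,Ko,DKKMT}. We know of no such proof for
Cockayne's model.

In this paper we prove (\ref{eq:S}) for all ratios $b/a$ (theorem
\ref{th:main}). We also prove that the same formula counts the tilings of
the \textbf{planar square} of side $a+b\sqrt2$, a case not considered in
\cite{GN1,GN2}. Thus a straight boundary costs no entropy per tile, in
contrast with rhombus tilings of polygons \cite{De}.

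Our transfer matrix is not that of \cite{GN1,GN2}. It is chosen so that two
families of Bethe roots lie on the unit circle, while the third one is
obtained from them by factorising a positive trigonometric polynomial. What
remains is a \textbf{strongly monotone real system}. It has a unique
solution, and every approximate solution is close to it, so that no
assumption on the roots is needed.

Several ingredients come from earlier work. The splitting of the lines into
two parities, and the form of the functions in section \ref{sec:limit}, are
due to de Gier and Nienhuis, who follow Kalugin. The identification of the
Perron root by continuation, and the use of convexity for real Bethe
equations, go back to Yang and Yang \cite{YY1,YY2}. The nets of section
\ref{sec:not} are octagonal analogues of the honeycombs of \cite{KT}; for the
related description of square--triangle tilings see \cite{Pu,ZJ}. The Bethe
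vectors are written as shuffle products, of the kind attached to quivers in
\cite{KS}.

Section \ref{sec:not} puts the model on the square lattice and defines the
transfer matrix. Section \ref{sec:alg} encodes the local rules in an algebra
whose twisted traces give eigenvectors. These traces are constructed in
section \ref{sec:NBA}, where the largest eigenvalue is found. Section
\ref{sec:limit} computes its asymptotics, and section \ref{sec:count} deduces
the number of tilings. Two calculations are left to appendix \ref{app}.

\section{Notations\label{sec:not}}

\subsection{Tilings and nets}

All tilings are edge-to-edge, with edges at multiples of $\pi/4$ from the
horizontal. No two triangles share their hypotenuse: such a pair is regarded
as a square. This is the ensemble of \cite{Co,GN1}. Let $\ell=a+b\sqrt2$. We
denote by $Z_{\rm sq}(a,b)$ the number of tilings of $[0,\ell]^2$, and by
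$Z_{\rm tor}(a,b)$ the number of tilings of $\CC/\ell\ZZ[i]$ up to translation.
By area there are $2ab$ rectangles, and the other tiles cover $a^2+2b^2$.
The sum of the angles then gives $D$ vertices on the torus.

Join each point of $\ZZ^2$ to its eight neighbours, and orient the edges in
the directions $(1,1)$, $(0,1)$, $(-1,1)$, $(-1,0)$. Multiplicities on edges of
these four types are written $r$, $v$, $l$, $h$ respectively.

\begin{definition}
A net is a choice of non-negative integer multiplicities such that:
\begin{itemize}
\item[(N1)] no unit square has two diagonals of positive multiplicity;
\item[(N2)] at each vertex, $r+2v+l$ and $v+l+h$ take the same values on the
incoming edges as on the outgoing edges.
\end{itemize}
\end{definition}
Condition (N2) is the conservation of $r(1,1)+v(0,2)+l(-1,1)+h(-2,0)$. Hence
the notion of net is invariant under all symmetries of $\ZZ^2$.

A horizontal (vertical) \emph{strip} is the set of edges joining two
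consecutive rows (columns), with their multiplicities. Let $\cN(a,b;a',b')$
be the set of nets with periods $(a,0)$ and $(0,a')$ such that, over one
period,
\begin{equation}\label{eq:flux}
\begin{array}{ll}
\sum r=\sum l\,,\quad \sum(v+l)=b &\mbox{in each horizontal strip,}\\[.5ex]
\sum r=\sum l\,,\quad \sum(h+l)=b' &\mbox{in each vertical strip.}
\end{array}
\end{equation}
We call $b,b'$ the fluxes. By (N2), each line of (\ref{eq:flux}) holds for all
strips once it holds for one. Also $\sum(r-l)$ is the same in all parallel
strips, so that the two conditions $\sum r=\sum l$ are equivalent.

\begin{lemma}\label{lem:nets}
Up to translation, tilings of $\CC/\ell\ZZ[i]$ are in bijection with nets in
$\cN(a,b;a,b)$. A strip without diagonals corresponds to a straight band of
squares and rectangles.
\end{lemma}
\prf
Let $\zeta=e^{i\pi/4}$. An edge vector lies either in $\ZZ[i]$ (even edge) or in
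$\zeta\ZZ[i]$ (odd edge). A square or triangle has edges of one parity, and a
rectangle has two edges of each. Lift the tiling to the plane, with a vertex
at $0$. Each vertex $z$ has a unique even part $X(z)\in\ZZ[i]$, such that
$z-X(z)\in\zeta\ZZ[i]$. Extend $X$ affinely to the tiles. Its derivative is the
identity on even tiles, zero on odd tiles, and an orthogonal projection on
rectangles. So $X$ is the gradient of a convex function, and its fibres are
convex. It is onto because $X(z)-az/\ell$ is bounded.

An interior point of an even tile is isolated in its fibre, hence is the
whole fibre. Therefore the images of the even tiles subdivide the plane into
lattice squares and half squares. Over an edge $e$ of this subdivision lies
a stack of $n(e)\geq0$ rectangles, and $n(e)>0$ if $e$ is a diagonal. Take
$n(e)$ as multiplicity; then (N1) holds. The fibre over a lattice point is a
convex polygon, possibly degenerate, bounded by the ends of these stacks.
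Its side perpendicular to $e$ has length $n(e)$ if $e$ is a diagonal and
$\sqrt2\,n(e)$ otherwise. The polygon closes, which is (N2). Conditions
(\ref{eq:flux}) say that the odd parts of the periods are $b\sqrt2$ and
$ib\sqrt2$.

Conversely, given a net, (N2) provides a convex piecewise linear function $f$
whose gradient jumps across each edge by the length just described. The sets
$x+\partial f(x)$ partition the plane \cite{Mi}. Faces give even tiles, and
edges give stacks of rectangles. Vertices give convex polygons with corners
in a translate of $\zeta\ZZ[i]$ and sides in the eight directions, and each of
these has exactly one tiling by odd tiles. The two constructions are inverse
to each other. Finally, along a strip without diagonals the transverse
derivative of $f$ is constant, which gives the last statement.
\finprf

\subsection{Transfer matrix}

Until the end of section \ref{sec:NBA}, $a$ is even and we set
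$$A=\frac a2+b\,.$$
The states are the horizontal strips $s$ of period $a$ that obey (N1) and
(\ref{eq:flux}). There are at most $2^{3a+2b}$ of them. We think of a diagonal
edge as one \emph{line} and of a vertical edge as two, counted with
multiplicity. A strip then carries $2b$ lines per period. We write $s\to s'$
if, at each vertex, as many lines of $s$ arrive as lines of $s'$ leave.

Let $M^+_x(s)$ be the sum of $v+l$ over the edges of $s$ arriving at the vertices
$1,\dots,x$, and $M^-_x(s)$ the same sum over the edges leaving them. If
$s\to s'$, (N2) fixes the multiplicities $h$ on the common row up to an
additive constant. The smallest possible value between columns $0$ and $1$ is
\begin{equation}\label{eq:h}
h(s,s')=\max_{0\leq x\leq a}\big(M^+_x(s)-M^-_x(s')\big).
\end{equation}
Let $d(s)$ be the total multiplicity of the diagonals of $s$ between these two
columns. For $0<q<1$ and $\epsilon=\pm1$, define
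\begin{equation}\label{eq:T}
T_\epsilon(q)_{s,s'}=\frac{\epsilon^{d(s)}\,q^{h(s,s')+d(s)/2}}{1-q}
\quad\mbox{if } s\to s'\,,
\end{equation}
and $0$ otherwise. The transfer matrix is $T=T_{+1}$. By construction,
\begin{equation}\label{eq:trace}
{\rm tr}\,T(q)^{a'}=\sum_{b'\geq0}|\cN(a,b;a',b')|\,q^{b'}.
\end{equation}

Let $1\leq x_1\leq\dots\leq x_{2b}\leq a$ be the starting points of the lines
of $s$. If $n$ of the numbers $x_j+j$ are even, we call $\kappa=|n-b|$ the
\emph{imbalance} of $s$. These numbers are distinct and lie in $[2,2A]$, so that
$b+\kappa\leq A$. Strips with $\kappa=0$ are called balanced. Strips without
diagonals are balanced.

\begin{lemma}
$T(q)$ is a direct sum of irreducible non-negative blocks, and $\kappa$ is
constant on each block.
\end{lemma}
\prf
Let $\bar s$ be $s$ turned upside down. If $s\to s'$, then
$s'\to\bar s'\to\bar s\to s$, which gives the first statement. By (N1) the lines
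keep their order across a strip. A diagonal changes the parity of $x_j+j$,
and the two lines of a vertical edge have opposite parities. So $n$ becomes
$2b-n$. As $a$ is even, a cyclic relabelling of the lines by one step has the
same effect.
\finprf

\section{Algebraic structures\label{sec:alg}}

\subsection{The algebra of edges}

Let $\cA$ be the algebra generated by $E_k,F_j$ ($j,k\in\ZZ$), with relations
\begin{equation}\label{eq:rel}
E_{k+1}E_k=0,\quad E_{k+2}E_k=E_{k+1}^2,\quad F_jF_{j-1}=0,\quad
F_jE_k=E_kF_j+F_{j-1}E_{k+2}.
\end{equation}
It has an automorphism $\tau$ given by $E_k\mapsto E_{k+1}$,
$F_j\mapsto F_{j-1}$. We set $F=F_0$ and
$$R_x=E_x,\qquad L_x=FE_x,\qquad V_x=FE_x^2,\qquad
L'_x=\tau(L_{x+1}),\qquad V'_x=\tau(V_x).$$
From left to right, the edges leaving the vertex $x$ are represented by
$F,L_x,V_x,R_x$, and those arriving at it by $R_x,V'_x,L'_x,F$.

\begin{lemma}
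Dropping the index $x$, and omitting terms with a negative exponent,
\begin{eqnarray}
F^hL^lV^vR^r&=&F^{v+l+h}R^{r+2v+l},\label{eq:out}\\
FR^r&=&R^rF+R^{r-1}L'+R^{r-2}V',\label{eq:FR}\\
FL'&=&FV'\ =\ L'V'\ =\ 0.\label{eq:zero}
\end{eqnarray}
\end{lemma}
\prf
Relations (\ref{eq:rel}) give $FR=RF+L'$, $L'R=V'$ and $V'R=0$, hence
(\ref{eq:FR}). They also give $FL'=FV'=0$ and $F_jE_kF_j=F_j^2E_k$. Then
$L'V'=F_{-1}^2E_{x+2}E_{x+1}^2=0$. Moreover $F$ commutes with $L$, and $R$ commutes
with $V$ by (\ref{eq:FR}) for $r=2,3$. It follows that $L^l=F^lR^l$ and
$V^v=F^vR^{2v}$. Moving $R^l$ through $V^v$ gives (\ref{eq:out}).
\finprf

\subsection{Eigenvectors from twisted traces}

To a strip we attach two words, ordered by increasing $x$:
$$W^-(s)=\prod_{x=1}^aL_x^{\,l}\,V_x^{\,v}\,R_x^{\,r}\,,\qquad
W^+(s)=\prod_{x=1}^aR_x^{\,r}\,(V'_x)^v\,(L'_x)^l\,.$$
The exponents are the multiplicities of the edges leaving $x$ for $W^-$, and
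arriving at $x$ for $W^+$. Both words lie in the span $\cA_b$ of the words with
$2b$ letters $E$ and $b$ letters $F$.

\begin{theorem}\label{th:twisted}
Let $q,\Lambda>0$ and $\epsilon=\pm1$. Let $\Psi$ be a linear form on $\cA_b$ such
that
\begin{equation}\label{eq:twist}
\Psi(WF_j)=q\,\Psi(F_jW),\qquad
\Psi(WE_{k+a})=\epsilon\,q^{-1/2}\,\Psi(E_kW),\qquad
\Psi\circ\tau=\Lambda^{-1}\Psi.
\end{equation}
Then $\Psi_s=\Psi(W^-(s))$ satisfies
\begin{equation}\label{eq:eig}
(1-q)\,\Lambda\,\Psi_{s'}=\sum_{s:\ s\to s'}\epsilon^{d(s)}\,q^{h(s,s')+d(s)/2}\,\Psi_s\,.
\end{equation}
\end{theorem}
\prf
Fix $s'$. A \emph{pattern} $p$ is a choice, at each $x=1,\dots,a$, of incoming
multiplicities $r,v,l$ with as many lines as $s'$ has leaving $x$. Then
$W^+(p)$, $M^+_x(p)$ and $h(p,s')$ are defined as for strips. Put $|p|=M_a^+(p)$,
and let $\emptyset$ be the pattern with $|\emptyset|=0$. For $p\neq\emptyset$,
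let $\partial p$ be obtained by changing the first primed letter of $W^+(p)$,
from $V'$ to $R^2$ or from $L'$ to $R$. By (\ref{eq:FR}) and (\ref{eq:zero}),
\begin{equation}\label{eq:step}
F\,W^+(p)=\sum_{\partial p'=p}W^+(p')+\delta_{p,\emptyset}\,W^+(\emptyset)\,F\,.
\end{equation}
By induction on $n$,
\begin{equation}\label{eq:all}
F^n\,W^+(\emptyset)=\sum_{|p|\leq n}W^+(p)\,F^{n-|p|}\,.
\end{equation}
This also holds for a single vertex. With (\ref{eq:out}), it then says that an
outgoing word $F^hL^lV^vR^r$ is the sum of all the incoming words allowed by
(N2). Applying this at $x=1,\dots,a$ in turn, we get
\begin{equation}\label{eq:sweep}
W^-(s')=\sum_{h(p,s')=0}W^+(p)\,F^{b-|p|}\,.
\end{equation}

Apply $\Psi$ to (\ref{eq:sweep}), bring the final letters $F$ to the front, and
use (\ref{eq:step}) in the terms with $p\neq\emptyset$. If $|p|=b$, then
$h(\partial^jp,s')=0$ exactly when $j\geq h(p,s')$. Treat (\ref{eq:all}) with $n=b$
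in the same way. With $\Xi=\Psi(F^bW^+(\emptyset))$, the results are
$$\Psi_{s'}=\sum_{|p|=b}\ \sum_{j=h(p,s')}^{b-1}q^j\,\Psi(W^+(p))+q^b\,\Xi\,,\qquad
\Xi=\sum_{|p|=b}\ \sum_{j=0}^{b-1}q^j\,\Psi(W^+(p))+q^b\,\Xi\,.$$
The second relation gives $(1-q)\Xi=\sum_{|p|=b}\Psi(W^+(p))$. Hence
$$(1-q)\,\Psi_{s'}=\sum_{|p|=b}q^{h(p,s')}\,\Psi(W^+(p))\,.$$

A pattern with $|p|=b$ obeys (\ref{eq:flux}). If it violates (N1), its word
contains $L'_xR_{x+1}=0$; for $x=a$ one first moves $R_1$ to the end. So only
strips $s\to s'$ contribute. For a strip, let $r_0,l_0$ be the diagonal
multiplicities between columns $0$ and $1$, one of which vanishes. By (N1)
there is a word $U$ with
$$\tau(W^-(s))=(L'_0)^{l_0}\,U\,R_{a+1}^{r_0}\,,\qquad
W^+(s)=R_1^{r_0}\,U\,(L'_a)^{l_0}\,.$$
Then (\ref{eq:twist}) gives $\Psi(W^+(s))=(\epsilon q^{1/2})^{d(s)}\Lambda^{-1}\Psi_s$.
\finprf

\section{Nested Bethe ansatz\label{sec:NBA}}

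We write $\av{u}$ for the mean of a function on the unit circle
$z=e^{i\vartheta}$, and $\tilde u$ for its conjugate function,
$\tilde u(\theta)={\rm p.v.}\,\av{u(\vartheta)\cot\frac{\theta-\vartheta}2}$.

\subsection{Bethe vectors}

The first level of roots consists of two lists of real numbers $\theta$, of
lengths $n_0$ and $n_1$, with $n_0+n_1=2b$. For $t>0$ set
\begin{equation}\label{eq:Y}
Y(\vartheta)=t\prod_\theta2\sin\frac{\vartheta-\theta}2\,,
\end{equation}
the product running over both lists. Suppose that $1+Y>0$. The second level
of roots $y_1,\dots,y_b$, and the number $q>0$, are defined by the
Fej\'er--Riesz factorisation
\begin{equation}\label{eq:FRiesz}
q\,\big(1+Y(\vartheta)\big)=|Q(e^{i\vartheta})|^2,\qquad
Q(z)=\prod_{j=1}^b(1-y_jz),\qquad 0<|y_j|<1\,.
\end{equation}
Thus $-\log q=\av{\log(1+Y)}$, and $\omega(\vartheta)=\sum_j\arg(1-y_je^{i\vartheta})$ is
the conjugate function of $\frac12\log(1+Y)$. The Bethe equations are
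\begin{equation}\label{eq:BE}
A\,\theta-\omega(\theta)=2\pi I_\theta\,,\qquad 2I_\theta\in\ZZ\,.
\end{equation}

Consider a word whose letters $E$ are $E_{k_1},\dots,E_{k_{2b}}$ and whose letters
$F$ are $F_{j_1},\dots,F_{j_b}$, in this order. Put $p_\mu=k_\mu+\mu$. Attach the
$\theta$'s bijectively to the letters $E$, so that one list (either one) goes
to the even $p_\mu$ and the other to the odd $p_\mu$. Attach the $y$'s
bijectively to the letters $F$. Summing over all attachments, define
\begin{equation}\label{eq:Psi}
\Psi(\mbox{word})=\sum\pm\,\prod_{\mu=1}^{2b}e^{i\theta_\mu p_\mu/2}\
\prod_{\nu=1}^by_\nu^{-j_\nu-\nu}
\prod_{E_{k_\mu}\ {\rm left\ of}\ F_{j_\nu}}\big(1-e^{i\theta_\mu}y_\nu\big).
\end{equation}
The sign is the product of the signs of the permutations of the two lists
and of the $y$'s.

\begin{lemma}\label{lem:BV}
Suppose that $\sum\theta=0$, that (\ref{eq:BE}) holds, and that
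$\epsilon=(-1)^{n_0-1+2I_\theta}$ does not depend on $\theta$. Then $\Psi$ is a
linear form on $\cA_b$, and it obeys (\ref{eq:twist}) with $\Lambda=1/(qt)$.
\end{lemma}
\prf
In $E_{k+1}E_k$ and in $F_jF_{j-1}$, two adjacent letters have equal exponents,
and the terms cancel in pairs. The factors $E_{k+2}E_k$ and $E_{k+1}^2$ differ by
the exchange of two adjacent $p_\mu$ of opposite parities, which does not
affect the sum. The last relation in (\ref{eq:rel}) is the expansion of a
factor $1-e^{i\theta}y$. So $\Psi$ is well defined.

As $\sum\theta=0$, we have $Y=t(-z)^b\prod_\theta(1-e^{i\theta}/z)$. The coefficient
of $z^b$ in (\ref{eq:FRiesz}), and the value at $z=1/y_j$, give
\begin{equation}\label{eq:y}
\prod_jy_j=qt\,,\qquad y_j^b=(-1)^{b-1}\,t\prod_\theta(1-e^{i\theta}y_j)\,.
\end{equation}
Move an initial $F_j$, carrying $y$, to the end of the word. The corresponding
term of (\ref{eq:Psi}) is multiplied by
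$(-1)^{b-1}y^{-b}\prod_jy_j\prod_\theta(1-e^{i\theta}y)=q$. Next move an initial
$E_k$, carrying $\theta$, to the end as $E_{k+a}$. Its $p_\mu$ increases by $2A-1$
and all the others decrease by $1$. As $n_0\equiv n_1\bmod2$, the factor is
$(-1)^{n_0-1}e^{iA\theta}/Q(e^{i\theta})$. This equals $\epsilon q^{-1/2}$, because
$Y(\theta)=0$ gives $Q(e^{i\theta})=q^{1/2}e^{i\omega(\theta)}$. Finally $\tau$
multiplies every term by $\prod_jy_j$.
\finprf

\subsection{Small values of $t$}

\begin{lemma}\label{lem:small}
Let $\kappa$ be the imbalance of some strip. Take lists of lengths
$n=b\pm\kappa$, with $I_\theta=-\frac{n-1}2,\dots,\frac{n-1}2$ in each. For small
$t>0$, equations (\ref{eq:BE}) have a solution, continuous in $t$, such that:
\begin{itemize}
\item[(i)] $q<1$, and $q\to1$ as $t\to0$;
\item[(ii)] $1/(qt)$ is the Perron root of every block of $T(q)$ with imbalance
$\kappa$;
\item[(iii)] $1/(qt)$ is an eigenvalue of the restriction of $T_\epsilon(q)$ to the
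balanced strips, with $\epsilon=(-1)^\kappa$.
\end{itemize}
\end{lemma}
\prf
The equations are real analytic near $t=0$, where $\omega=0$ and $q=1$. The
implicit function theorem gives a unique solution near
$\theta=2\pi I_\theta/A$. By uniqueness, equal $I_\theta$ give equal roots and
opposite $I_\theta$ give opposite roots. So lemma \ref{lem:BV} applies, with
$\epsilon=1$. By (\ref{eq:y}) the $y_j$ tend to $0$. They are then simple roots of
the second equation in (\ref{eq:y}), hence distinct.

In $W^-(s)$ all letters $F$ have index $0$, and $p_\mu=x_\mu+\mu$. Fix the
attachment of the $\theta$'s. The sum over the $y$'s in (\ref{eq:Psi}) equals
$\det(y_j^{-\nu})\neq0$ times a symmetric polynomial in the $y$'s with constant
term $1$. Therefore $\Psi_s/\det(y_j^{-\nu})$ tends to a sum, over the ways of
matching lists with parities, of products of two determinants
$\det(e^{i\pi I_\theta p_\mu/A})$. For our choice of $I_\theta$, such a determinant is
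$$\prod_{\mu<\mu'}2i\sin\frac{\pi(p_{\mu'}-p_\mu)}{2A}\,,$$
and all the sines are positive. After a common normalisation, the real part
of $\Psi_s$ is thus positive on all strips of imbalance $\kappa$. It solves
(\ref{eq:eig}), which gives (i). The Perron--Frobenius theorem gives (ii).

For (iii), note that $2\kappa$ roots occur in the longer list only. Transfer
$\kappa$ of them to the shorter list, choosing them in opposite pairs apart
from at most one. This changes neither $Y$ nor (\ref{eq:BE}). Lemma \ref{lem:BV}
now applies with $n_0=n_1=b$ and $\epsilon=(-1)^\kappa$, and the vector $(\Psi_s)$ is
supported on balanced strips. Take for $s$ a single vertical edge of
multiplicity $b$. The above limit is then a product of two non-zero
Vandermonde determinants and of $2\cos(\pi I/A)$, where $I$ is the unpaired
value, or $0$ if there is none. As $|I|<A/2$, the vector does not vanish.
\finprf

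\subsection{Arbitrary values of $t$}

Now take both lists equal to $\theta=(\theta_1,\dots,\theta_b)\in\RR^b$. Then
$Y=t\prod_k|z-e^{i\theta_k}|^2\geq0$, so that (\ref{eq:FRiesz}) makes sense for all
$\theta$ and $t$. Put $I_k=k-\frac{b+1}2$ and
$$\eta=\log t,\qquad m=-\log q,\qquad G_k=A\theta_k-\omega(\theta_k)-2\pi I_k\,.$$
Both $m>0$ and $G$ are real analytic functions of $(\theta,\eta)\in\RR^{b+1}$.

\begin{lemma}\label{lem:mono}
For any two points $(\theta,\eta)$ and $(\theta^*,\eta^*)$,
\begin{equation}\label{eq:mono}
(G-G^*)\cdot(\theta-\theta^*)+\frac12(m-m^*)(\eta-\eta^*)\ \geq\
\frac{a+b}2\,|\theta-\theta^*|^2\,.
\end{equation}
\end{lemma}
\prf
Write $\omega_k=\omega(\theta_k)=\frac12\av{\log(1+Y)\cot\frac{\theta_k-\vartheta}2}$.
Differentiating under the mean,
$$\frac{\partial\omega_k}{\partial\eta}
=\frac12\Big\langle\frac Y{1+Y}\cot\frac{\theta_k-\vartheta}2\Big\rangle
=\frac12\frac{\partial m}{\partial\theta_k}\,,\qquad
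\frac{\partial m}{\partial\eta}\geq0\,.$$
So the mixed terms cancel in the infinitesimal form of (\ref{eq:mono}). It
remains to show that, for a variation $\dot\theta$ at fixed $t$,
\begin{equation}\label{eq:hess}
\sum_k\dot\theta_k\,\dot\omega_k\leq\frac b2\,|\dot\theta|^2\,.
\end{equation}
Let $\xi_k=e^{i\theta_k}$. From (\ref{eq:FRiesz}),
\begin{equation}\label{eq:ygen}
t\prod_k\frac{(1-\xi_ky_j)^2}{-\xi_ky_j}=-1\,,\qquad
\prod_jy_j\prod_k\xi_k=qt\,.
\end{equation}
The numbers $w_{kj}=(1+\xi_ky_j)/(1-\xi_ky_j)$ have positive real part. In
particular $\sum_kw_{kj}\neq0$, so the $y_j$ are simple roots and depend smoothly
on $\theta$. Put $\lambda_j=\dot y_j/y_j$. Then (\ref{eq:ygen}) gives
$$\sum_kw_{kj}\,(i\dot\theta_k+\lambda_j)=0\,,\qquad
\im\sum_j\lambda_j=-\sum_k\dot\theta_k\,.$$
On the other hand,
$\dot\omega_k=\frac12\im\sum_j(1-w_{kj})(i\dot\theta_k+\lambda_j)$. These three
relations yield
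$$\sum_k\dot\theta_k\,\dot\omega_k=\frac b2|\dot\theta|^2
-\frac12\Big(\sum_k\dot\theta_k\Big)^2
-\frac12\sum_{k,j}|i\dot\theta_k+\lambda_j|^2\,\re w_{kj}\,,$$
which proves (\ref{eq:hess}).
\finprf

\subsection{Final form of the largest eigenvalue}

\begin{theorem}\label{th:eig}
For every $t>0$, the equations $G=0$ have a unique solution in $\RR^b$. The
corresponding $q=q(t)$ takes all values in $(0,1)$, and the spectral radius of
$T(q)$ is
\begin{equation}\label{eq:Lambda}
\Lambda(q)=\frac1{q\,t}\,.
\end{equation}
It is the Perron root of every balanced block. In particular $\Lambda$ is
increasing and real analytic on $(0,1)$.
\end{theorem}
\prf
By lemma \ref{lem:mono}, $\theta\mapsto G$ is strongly monotone. It is therefore a
bijection of $\RR^b$ with invertible Jacobian, and its zero is real analytic in
$t$. For small $t$, this zero is the solution of lemma \ref{lem:small} with
$\kappa=0$. We have $q\to1$ as $t\to0$, and $q\leq1/t$ by (\ref{eq:ygen}).

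The Perron root of a block is simple, hence real analytic in $q\in(0,1)$. For a
balanced block, its value at $q(t)$ is $1/(qt)$ for small $t$, hence for all
$t$. For any other block, lemma \ref{lem:small} shows that it annihilates the
characteristic polynomial of the balanced part of $T_\epsilon(q)$ for $q$ near
$1$, hence for all $q$. The entries of $T_\epsilon$ and $T$ have the same moduli. So
this root does not exceed the Perron root of the balanced blocks.
\finprf

\begin{rmk}
For $b=1$ the theorem gives $\Lambda=1/(1-\sqrt q)$. For $a=b=2$ it gives
$(1-q)\Lambda=1+q/2+\sqrt{2q+q^2/4}$. This is the Perron root of
$(q^{|j-k|/2})_{0\leq j,k\leq2}$, as one also finds by listing the strips.
\end{rmk}

Set $\varphi(m)=\log\Lambda(e^{-m})$. Then (\ref{eq:Lambda}) reads
$\varphi(m)=m-\eta$ on solutions of $G=0$. Approximate solutions give nearly the
same information.

\begin{lemma}\label{lem:stab}
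Let $\varrho>0$, and suppose that $|G^*_k|\leq\varrho$ for all $k$ at a point
$(\theta^*,\eta^*)$. Then there is $m>0$ with
$$|m-m^*|\leq\varrho\,,\qquad|\varphi(m)-(m^*-\eta^*)|\leq2\varrho\,.$$
\end{lemma}
\prf
Let $m(\eta)$ be the value of $m$ on the exact solution. Completing the square in
(\ref{eq:mono}) gives
$(m(\eta)-m^*)(\eta-\eta^*)\geq-|G^*|^2/(a+b)\geq-\varrho^2$. So
$m(\eta^*+\varrho)\geq m^*-\varrho$ and $m(\eta^*-\varrho)\leq m^*+\varrho$. By
continuity, $|m(\eta)-m^*|\leq\varrho$ for some $\eta$ with
$|\eta-\eta^*|\leq\varrho$.
\finprf

\section{Thermodynamic limit\label{sec:limit}}

\subsection{Trial densities\label{sec:trial}}

In this subsection $a,b$ are positive real numbers, and $A=\frac a2+b$. For
$0<\gamma<\pi$, the relation
\begin{equation}\label{eq:chi}
\tan\frac\chi2=\frac{1-z}{1+z}\,\tan\frac\gamma2
\end{equation}
maps the unit disc conformally onto $0<\re\chi<\pi$, with $\chi(0)=\gamma$. Let
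$\Gamma_-$ be the arc $|\vartheta|<\pi-\gamma$, and $\Gamma_+$ the complementary open
arc. We have $\chi=-i\sigma$ on $\Gamma_-$ and $\chi=\pi-i\sigma$ on $\Gamma_+$, with
$\sigma>0$ on the upper half circle. If $d$ is the distance to the nearest
endpoint of the arcs, $e^{|\im\chi|}$ is of order $1/d$. Define
\begin{equation}\label{eq:psi}
\psi_+=c_1\cos\frac\chi4+c_3\cos\frac{3\chi}4\,,\qquad
\psi_-=\frac1{\sqrt2}\Big(c_1\cos\frac{\pi-\chi}4-c_3\cos\frac{3(\pi-\chi)}4\Big).
\end{equation}
The real constants $c_1,c_3$ are fixed by the values $\psi_+(0)=A$ and
$\psi_-(0)=\frac{a+b}2$ at $z=0$. This linear system has determinant
$-\frac12\sin\gamma$. From (\ref{eq:psi}),
\begin{equation}\label{eq:bc}
\psi_+=2\re\psi_-\ \mbox{ on }\Gamma_-\,,\qquad
\psi_-=\re\psi_+\ \mbox{ on }\Gamma_+\,.
\end{equation}

Let $\Phi_\pm$ solve $z\Phi_\pm'=\psi_\pm(0)-\psi_\pm$ with $\Phi_\pm(\pm1)=0$. Since
$\psi_\pm=O(d^{-3/4})$, these functions are continuous on the closed disc and
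absolutely continuous on the circle. There $\Phi_\pm=u_\pm+i\tilde u_\pm$, with
\begin{equation}\label{eq:uprime}
u_\pm'=\im\psi_\pm\,,\qquad\tilde u_\pm'=\psi_\pm(0)-\re\psi_\pm\,.
\end{equation}
By (\ref{eq:bc}), $u_\pm$ vanishes outside $\Gamma_\pm$. We put
$$m_\pm(\gamma)=2\Phi_\pm(0)=2\av{u_\pm}\,,\qquad u=u_+-u_-\,,\qquad
d\nu={\bf1}_{\Gamma_-}\,\psi_+\,\frac{d\vartheta}{2\pi}\,.$$
Equations (\ref{eq:bc}) and (\ref{eq:uprime}) give
$\tilde u'=\frac b2-\pi\,d\nu/d\vartheta$. Hence $\nu$ has total mass $b$, and comparing
Fourier coefficients we find
\begin{equation}\label{eq:pot}
u(\vartheta)=\frac{m_+-m_-}2+\int\log|e^{i\vartheta}-e^{i\theta}|\,d\nu(\theta)\,.
\end{equation}
Integrating (\ref{eq:uprime}) also gives the continuum form of (\ref{eq:BE}):
\begin{equation}\label{eq:contBE}
A\,\theta-\tilde u_+(\theta)=2\pi\int_0^\theta d\nu\qquad\mbox{on }\Gamma_-\,.
\end{equation}

Define $\gamma_0$ by $\tan\frac{\gamma_0}4=\frac a{a+2b}$. In appendix \ref{app} we check
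that, at $\gamma=\gamma_0$,
\begin{equation}\label{eq:facts}
c_1>0,\quad c_3=0,\quad\frac{dc_3}{d\gamma}>0,\quad
\frac{dm_+}{d\gamma}=a,\quad\frac{dm_-}{d\gamma}=-b,\quad
a\,m_-+b\,m_+=S(a,b).
\end{equation}

\begin{lemma}\label{lem:sign}
Let $\gamma=\gamma_0+\delta$ with $\delta\geq0$ small. Then $\nu$ is positive, and
$\max(u,0)=u_++g$, where $g$ and $\tilde g$ are continuous. They vanish for
$\delta=0$, and $\|g\|_\infty+\|\tilde g\|_\infty=o(\delta)$.
\end{lemma}
\prf
We have $0\leq c_3=O(\delta)$, so that $\psi_+>0$ on $\Gamma_-$. The functions $u_\pm$ are
even. On the upper halves of $\Gamma_+$ and $\Gamma_-$ respectively,
$$u_+'=\frac1{\sqrt2}\Big(c_1\sinh\frac\sigma4+c_3\sinh\frac{3\sigma}4\Big),\qquad
u_-'=\frac12\Big(-c_1\sinh\frac\sigma4+c_3\sinh\frac{3\sigma}4\Big).$$
Integrate from the common endpoint. We get $u_+\geq0$, so that
$g=\max(-u_-,0)$, and $u_-\geq C^{-1}d^{3/4}-C\delta\,d^{1/4}$ on $\Gamma_-$. Hence $g$ is
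supported where $d=O(\delta^2)$, and there $g'=O(\delta\,d^{-3/4})$. Now $\tilde g$ is
the convolution of $g'$ with a logarithmic kernel. So it is continuous, and
both norms are $O(\delta^{3/2}\log\frac1\delta)$.
\finprf

\subsection{Asymptotics of the largest eigenvalue}

\begin{theorem}\label{th:limit}
Let $a\to\infty$ through even integers, with $b/a\to\beta\in(0,\infty)$. Let $m_\pm$ and
$\gamma_0$ be those of section \ref{sec:trial} for the pair $(1,\beta)$. One can choose
$q=q_{a,b}\in(0,1)$ such that
$$-\frac{\log q}a\to m_+(\gamma_0)\,,\qquad
\frac{\log\Lambda(q)}a\to m_-(\gamma_0)\,,\qquad
\frac{d\log\Lambda}{d\log q}\to\beta\,.$$
\end{theorem}
\prf
Fix a small $\delta\geq0$, and use the objects of section \ref{sec:trial} for
$(1,\beta)$ and $\gamma=\gamma_0+\delta$. Define a trial point by
$$\int_0^{\theta_k^*}d\nu=\frac\beta b\,I_k\,,\qquad\eta^*=a\,(m_+-m_-)\,.$$
The measure with mass $1/a$ at each $\theta_k^*$ tends weakly to $\nu$. The $n$th
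Fourier coefficient of the logarithmic kernel is $O(1/n)$. So (\ref{eq:pot})
gives $\frac1{2a}\log Y^*\to u$ in $L^2$, and therefore
$\frac1{2a}\log(1+Y^*)\to u_++g$ in $L^2$. It follows that
$$m^*/a\to m_++2\av g\,,\qquad\omega^*/a\to\tilde u_++\tilde g\quad\mbox{in }L^2\,.$$
The derivative of $\arg(1-ye^{i\vartheta})$ is at most $\frac12$ when $|y|<1$. Thus
$\omega^*(\vartheta)-b\vartheta/2$ is monotone. Since the limit is continuous, the
convergence of $\omega^*/a$ is uniform. By (\ref{eq:contBE}),
$$\limsup\ a^{-1}\max_k|G_k^*|\leq\|\tilde g\|_\infty\,.$$

Lemmas \ref{lem:stab} and \ref{lem:sign}, together with (\ref{eq:facts}), now give
numbers $m^\delta$ such that
$$\frac{m^\delta}a=m_+(\gamma_0)+\delta+o(\delta)+o(1)\,,\qquad
\frac{\varphi(m^\delta)}a=m_-(\gamma_0)-\beta\,\delta+o(\delta)+o(1)\,.$$
Here $o(1)$ refers to $a\to\infty$ at fixed $\delta$, and the terms $o(\delta)$ are
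uniform in $a$ and absent for $\delta=0$. Let $\delta\to0$ slowly enough as
$a\to\infty$. The chord of $\varphi$ between $m^0$ and $m^\delta$ has slope tending to
$-\beta$. Choose $m$ between them at which $\varphi'$ equals this slope, and set
$q=e^{-m}$. As $\varphi$ is monotone, all three limits follow.
\finprf

\section{Number of tilings\label{sec:count}}

\begin{theorem}\label{th:main}
For positive integers $a,b$ with $a+b\to\infty$,
$$\log Z_{\rm tor}(a,b)=S(a,b)+o(D)\,,\qquad\log Z_{\rm sq}(a,b)=S(a,b)+o(D)\,.$$
The entropy per vertex $S/D$, as a function of $a/b$, is largest exactly at
$a/b=\sqrt2$, where it equals
$$\log4-\sqrt2\,\log(1+\sqrt2)=0.13984\dots$$
\end{theorem}
\prf
Let $N(a,b)=|\cN(a,b;a,b)|$. By lemma \ref{lem:nets},
$Z_{\rm tor}\leq N\leq a^2Z_{\rm tor}$. We use the following exchange property.
Among the nets of $\cN(a,b;a',b')$, fix the strip between rows $0,1$ and the
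strip between columns $0,1$. Every edge leaving the \emph{cell}
$\{1,\dots,a\}\times\{1,\dots,a'\}$ is then fixed. So the translates of this cell
can be filled independently, using any of these nets.

\paragraph{Reductions.}
The exchange property gives
\begin{equation}\label{eq:double}
N(2a,2b)\geq\big(2^{-6a-4b}\,N(a,b)\big)^4\,.
\end{equation}
The boundary of $[0,\ell]^2$ can be divided into edges in at most $2^{4(a+b)}$
ways. Take four tilings of the square with the same boundary, and reflect
them into the four quarters of a torus of side $2\ell$. Merge the triangles
that now share a hypotenuse. The four tilings can be recovered once a corner
is marked, so that
\begin{equation}\label{eq:reflect}
4D\,Z_{\rm tor}(2a,2b)\geq\big(2^{-4(a+b)}\,Z_{\rm sq}(a,b)\big)^4\,.
\end{equation}
Since $S$ is homogeneous of degree $2$, it is enough to prove the upper bound
for $N(a,b)$ with $a$ even.

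Passing to a subsequence, assume that $b/a\to\beta\in[0,\infty]$. If $\beta$ is $0$ or
$\infty$, then $S=o(D)$. A net has total multiplicity at most $3ab$ on $4a^2$ edges,
which gives $\log N=o(D)$ in these cases. Nets without diagonals show that
both numbers of tilings are positive. So we may assume $0<\beta<\infty$.

\paragraph{Upper bound.}
For even $a$, (\ref{eq:trace}) gives
$N(a,b)\leq2^{3a+2b}\,q^{-b}\Lambda(q)^a$. Take $q$ from theorem \ref{th:limit} and use
the last relation in (\ref{eq:facts}). We get $\log N\leq a^2S(1,\beta)+o(a^2)$.

\paragraph{Lower bound.}
Let $\varepsilon>0$. Apply theorem \ref{th:limit} with a ratio slightly smaller than
$\beta$. It gives a large even $a_0$, an integer $b_0<\beta a_0$ and a value of $q$
such that
$$\bar\beta=\frac{d\log\Lambda}{d\log q}<\beta\,,\qquad
\log\Lambda-\bar\beta\log q\geq a_0\,\big(S(1,\beta)-\varepsilon\big)\,.$$
Let $s_0$ be a strip without diagonals. Its block has Perron root $\Lambda$, and it
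is aperiodic because $s_0\to s_0$. Expand $1/(1-q)$ in (\ref{eq:T}), divide by
$\Lambda$ and conjugate the block by its Perron vector. This defines a Markov
chain of strips and horizontal multiplicities. The exponent of $q$ has
stationary mean $\bar\beta$ per step, and a closed path of length $n$ and flux $b'$
has probability $q^{b'}\Lambda^{-n}$. The probability of being back at $s_0$ has a
positive limit. By the law of large numbers, for large $n$ there is
$b'<\beta n$ such that $\cN(a_0,b_0;n,b')$ contains at least
$e^{a_0n(S(1,\beta)-2\varepsilon)}$ nets with $s_0$ between rows $0$ and $1$. Fixing also
the strip between columns $0$ and $1$ costs a factor at most $2^{3n+2b'}$. As
$a_0$ is large, the cell keeps at least
\begin{equation}\label{eq:fill}
e^{a_0n(S(1,\beta)-3\varepsilon)}
\end{equation}
fillings. We now keep all these data fixed, and build nets in $\cN(a,b;a,b)$
for large $a$ of either parity.

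Take one of the above nets and keep its rows $1,\dots,n$, together with the two
adjacent copies of $s_0$. Put no horizontal edge on rows $0$ and $n+1$, and
reflect in these two rows. This gives a net of vertical period $2n+2$, whose
vertical strips have flux $2b'$. Keep the vertical strips between columns $0$
and $ka_0+1$, where $k=\lfloor(a-2n-2)/a_0\rfloor$.

Now exchange the roles of the two axes, so that a horizontal edge counts as
two lines. The lines ending on column $ka_0+1$ are symmetric about row $n+1$,
and none is on row $0$. Append $n$ vertical strips in which each line moves
diagonally towards row $n+1$. There it meets its mirror image, and the pair
goes on horizontally. These strips obey (N1) and (\ref{eq:flux}). Do the same
to the left of column $0$. Join the two ends by strips with a single
horizontal edge, so as to reach the period $a$; at least one such strip is
used. In each new column, take the smallest vertical multiplicities allowed
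by (N2). The new columns are bounded in number and their multiplicities are
bounded, independently of $a$. So the horizontal strips have flux
$kb_0+O(1)$.

The strip between rows $0$ and $1$ still has no diagonals. Stack
$\lfloor a/(2n+2)\rfloor$ periods, and repeat this strip to reach the height $a$.
For large $a$ both fluxes are less than $b$. Raise them to $b$ by adding a
constant multiplicity along one column and along one row, outside the cells.

We have obtained a net in $\cN(a,b;a,b)$ containing $a^2/(a_0(n+1))-O(a)$ copies
of the cell or of its mirror image. Each can be refilled independently, in
the number of ways (\ref{eq:fill}). All the resulting nets have a horizontal
and a vertical strip without diagonals. By lemma \ref{lem:nets}, their tilings
can be cut open into tilings of $[0,\ell]^2$, and at most $a^2$ nets give the same
one. Letting $a\to\infty$, then $n\to\infty$ and $\varepsilon\to0$, proves the lower bound
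for both $Z_{\rm tor}$ and $Z_{\rm sq}$.

\paragraph{Maximum.}
With $\alpha=\gamma_0/4$, we have $a^2/(2D)=\sin^2\alpha$ and
$b^2/D=\sin^2(\frac\pi4-\alpha)$. Expanding ${\sf H}$ about $\frac12$,
$$\frac SD=\log2-\sum_{j\geq1}\frac{\cos^{2j}2\alpha+\sin^{2j}2\alpha}{2j\,(2j-1)}\,.$$
By convexity this is largest exactly at $\alpha=\pi/8$, that is $a=b\sqrt2$. The
value follows from
${\sf H}(\sin^2\alpha)=\cos2\alpha\,\log\tan\alpha-\log(\sin\alpha\cos\alpha)$.
\finprf

\section{Conclusion}

We have proved the entropy formula of de Gier and Nienhuis on the whole line
of fourfold symmetric tilings, and extended it to a fixed boundary. The
entropy per unit area at the eightfold point is
$\frac{1+\sqrt2}{2\sqrt2}\big(\log4-\sqrt2\log(1+\sqrt2)\big)=0.11936\dots$, as
they predicted.

We have not treated phason strains that break the fourfold symmetry. In
particular, we do not prove that the eightfold point maximises the entropy
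among all strains. Theorem \ref{th:eig} holds for every $q$, so it applies to
rectangular tori as well, although we have no closed formula there. For
sheared tori the condition $\sum r=\sum l$ fails, and with it the reduction to a
positive trigonometric polynomial.

\appendix
\section{Functions appearing in the thermodynamic limit\label{app}}

We prove (\ref{eq:facts}). Let $\gamma=\gamma_0=4\alpha$. The conditions at $z=0$ are
solved by $c_3=0$ and $c_1=\sqrt{D/2}$, for which
\begin{equation}\label{eq:c1}
c_1\cos\alpha=\frac a2+b\,,\qquad c_1\sin\alpha=\frac a2\,.
\end{equation}
The substitution $(z,\chi,\gamma,c_3)\to(-z,\pi-\chi,\pi-\gamma,-c_3)$ preserves
(\ref{eq:chi}) and exchanges $\psi_+$ with $\sqrt2\,\psi_-$. From (\ref{eq:chi}),
$$z\frac{\partial\chi}{\partial z}=\frac{\cos\gamma-\cos\chi}{\sin\gamma}\,,\qquad
\frac{\partial\chi}{\partial\gamma}=\frac{\sin\chi}{\sin\gamma}\,.$$

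\paragraph{Derivatives.}
Try $dc_1/d\gamma=-\frac14c_1\cot\gamma$ and $dc_3/d\gamma=c_1/(4\sin\gamma)$. Then, at
fixed $z$,
$$\frac{\partial\psi_+}{\partial\gamma}
=\frac{c_1}4\,\frac{\cos\chi-\cos\gamma}{\sin\gamma}\,\cos\frac\chi4
=-z\frac\partial{\partial z}\Big(c_1\sin\frac\chi4\Big),$$
which vanishes at $z=0$. The two trial formulas are invariant under the above
substitution, so $\psi_-(0)$ is stationary too. They are therefore the actual
derivatives. Using $\Phi_\pm(\pm1)=0$, we get
$$\frac{\partial\Phi_+}{\partial\gamma}=c_1\sin\frac\chi4\,,\qquad
\frac{\partial\Phi_-}{\partial\gamma}=-\frac{c_1}{\sqrt2}\sin\frac{\pi-\chi}4\,.$$
At $z=0$, (\ref{eq:c1}) gives $dm_+/d\gamma=a$ and $dm_-/d\gamma=-b$.

\paragraph{Values.}
We have $m_+=2\int_0^1(\psi_+-\psi_+(0))\,dz/z$. Putting $\chi=4x$, we find
$m_+=2c_1K(\alpha)$ and likewise $m_-=\sqrt2\,c_1K(\frac\pi4-\alpha)$, where
$$K(\alpha)=\int_0^\alpha(\cos x-\cos\alpha)\,\frac{4\sin4\alpha}{\cos4x-\cos4\alpha}\,dx\,.$$
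With $\alpha_j=\alpha+j\pi/2$,
$$\frac{4\sin4\alpha}{\cos4x-\cos4\alpha}=\sum_{j=0}^3\frac{\sin\alpha_j}{\cos x-\cos\alpha_j}\,,
\qquad
\int_0^\alpha\frac{\sin\alpha_j\,dx}{\cos x-\cos\alpha_j}
=\log\frac{\sin(\alpha+j\pi/4)}{\sin(j\pi/4)}\quad(j\neq0).$$
Since $\sum_j\sin\alpha_j=0$, writing $c=\cos\alpha$ and $s=\sin\alpha$ we obtain
$$K(\alpha)=-(c+s)\log(c+s)-2c\log c-(c-s)\log(c-s)\,.$$
By (\ref{eq:c1}),
\begin{eqnarray*}
m_+&=&2(a+2b)\log\frac D{a+2b}-2(a+b)\log(a+b)-2b\log b\,,\\
m_-&=&2(a+b)\log\frac D{a+b}-(a+2b)\log(a+2b)-a\log a\,.
\end{eqnarray*}
Therefore
$$a\,m_-+b\,m_+=2D\log D-a^2\log a-(a+2b)^2\log(a+2b)-2b^2\log b-2(a+b)^2\log(a+b).$$
This equals (\ref{eq:S}), because $a^2+(a+2b)^2=2D$ and $b^2+(a+b)^2=D$.

\begin{thebibliography}{99}

\bibitem{El} V. Elser, \textsl{Comment on ``Quasicrystals: a new class of ordered
structures''}, Phys. Rev. Lett. \textbf{54} (1985) 1730.

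\bibitem{He} C.L. Henley, \textsl{Random tiling models}, in Quasicrystals: The
State of the Art, World Scientific (1991) 429.

\bibitem{Wi} M. Widom, \textsl{Bethe ansatz solution of the square-triangle random
tiling model}, Phys. Rev. Lett. \textbf{70} (1993) 2094.

\bibitem{Ka} P.A. Kalugin, \textsl{The square-triangle random-tiling model in the
thermodynamic limit}, J. Phys. A \textbf{27} (1994) 3599.

\bibitem{Co} E. Cockayne, \textsl{Atomistic octagonal random-tiling model},
J. Phys. A \textbf{27} (1994) 6107.

\bibitem{GN1} J. de Gier and B. Nienhuis, \textsl{Exact solution of an octagonal
random tiling model}, Phys. Rev. Lett. \textbf{76} (1996) 2918,
\texttt{solv-int/9602002}.

\bibitem{GN2} J. de Gier and B. Nienhuis, \textsl{The exact solution of an
octagonal rectangle-triangle random tiling}, J. Stat. Phys. \textbf{87} (1997)
415, \texttt{solv-int/9610009}.

\bibitem{GN3} J. de Gier and B. Nienhuis, \textsl{Bethe ansatz solution of a
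decagonal rectangle-triangle random tiling}, J. Phys. A \textbf{31} (1998) 2141.

\bibitem{Ni} B. Nienhuis, \textsl{Tiles and colors}, \texttt{cond-mat/0005274}.

\bibitem{YY1} C.N. Yang and C.P. Yang, \textsl{One-dimensional chain of anisotropic
spin-spin interactions I}, Phys. Rev. \textbf{150} (1966) 321.

\bibitem{Ko} K.K. Kozlowski, \textsl{On condensation properties of Bethe roots
associated with the XXZ chain}, \texttt{arXiv:1508.05741}.

\bibitem{DKKMT} H. Duminil-Copin, K.K. Kozlowski, D. Krachun, I. Manolescu and
T. Tikhonovskaia, \textsl{On the six-vertex model's free energy},
\texttt{arXiv:2012.11675}.

\bibitem{De} N. Destainville, \textsl{Entropy and boundary conditions in random
rhombus tilings}, J. Phys. A \textbf{31} (1998) 6123.

\bibitem{YY2} C.N. Yang and C.P. Yang, \textsl{Thermodynamics of a one-dimensional
system of bosons with repulsive delta-function interaction},
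J. Math. Phys. \textbf{10} (1969) 1115.

\bibitem{KT} A. Knutson and T. Tao, \textsl{The honeycomb model of $GL_n(\CC)$ tensor
products I}, J. Amer. Math. Soc. \textbf{12} (1999) 1055.

\bibitem{Pu} K. Purbhoo, \textsl{Puzzles, tableaux and mosaics},
\texttt{arXiv:0705.1184}.

\bibitem{ZJ} P. Zinn-Justin, \textsl{Littlewood--Richardson coefficients and
integrable tilings}, \texttt{arXiv:0809.2392}.

\bibitem{KS} M. Kontsevich and Y. Soibelman, \textsl{Cohomological Hall algebra,
exponential Hodge structures and motivic Donaldson--Thomas invariants},
Commun. Number Theory Phys. \textbf{5} (2011) 231.

\bibitem{Mi} G.J. Minty, \textsl{Monotone (nonlinear) operators in Hilbert space},
Duke Math. J. \textbf{29} (1962) 341.

\end{thebibliography}

\end{document}
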